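# Random wells shrink the Wulff shape by affine curve shortening

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how a weak Gaussian random field renormalizes surface tension in the plane: the Wulff shape evolves by the affine curve shortening flow, with time proportional to the logarithm of the length scale. For the Cahn–Hilliard energy with random wells, this gives the exact homogenization threshold and the Γ-limit at the critical scaling. For the planar random-field Ising model, it gives the sharp asymptotics of the logarithm of the correlation length at every subcritical temperature.

## 1. Introduction

### Previous results

Consider a Cahn–Hilliard energy with interface width $\varepsilon$ and a potential oscillating on a scale $\delta\ll\varepsilon$. If the wells are fixed, then under broad conditions the sharp-interface limit is that of the averaged potential [CFG, Wo, MW]. If the wells move, Wojtowytsch [Wo] needs $\delta\ll\varepsilon^{3/2}$, and shows that for larger $\delta$ the minimal energy can diverge. This leaves open what happens to the surface tension once the minimum is subtracted. For random wells, Dirr and Orlandi [DO] obtained a perimeter limit in dimensions at least three, with a logarithmically weak field. The critical dimension is two.

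The lattice version of the problem is the random-field Ising model (RFIM). In the plane, a field of any strength $h>0$ destroys long-range order [AW]. The length $\psi$ at which this happens satisfies
$$c\le h^{4/3}\log\psi\le C .$$
This is due to Ding and Wirth [DW], with the lower bound at positive temperature due to [DZ, DHX].

Sharp constants are known for two continuum problems. Let $\mathcal H_N$ be the set of continuous functions on $[0,1]$ that vanish at the endpoints and are affine on each $[i/N,(i+1)/N]$. Let $\xi(f)$ be the integral of planar white noise over the signed region between the graph of $f$ and the axis. Otto and Palmieri [OP, Theorem 1], following [OPW], proved that there is $\alpha\in(0,\infty)$ such that
$$\frac1{\log N}\max_{f\in\mathcal H_N}\Big(\xi(f)-\frac12\int_0^1 f'^2\Big)\to\alpha\quad\text{in probability as }N=2^j\to\infty.\tag{1}$$
Cheng, Otto and Palmieri [COP] then showed that the maximal ratio of white noise to Euclidean perimeter, over polygons with sides at least $1$ in a ball of radius $L$, is asymptotic to $(\frac43\alpha\log L)^{3/4}$.

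These results do not identify a Γ-limit or treat anisotropy, and they leave open whether $h^{4/3}\log\psi$ converges. We settle these questions.

### New results

Let $K\subset\mathbb R^2$ be an origin-symmetric convex body with support function $\sigma$, and put $\mathrm{Per}_K(E)=\int_{\partial^*E}\sigma(\nu)$. All perimeters are taken in $\mathbb R^2$. The *affine curve shortening flow* $K_t$ moves $\partial K$ inward with speed $(\text{curvature})^{1/3}$. With primes denoting angular derivatives,
$$\partial_t\sigma_t=-(\sigma_t+\sigma_t'')^{-1/3},\qquad\sigma_0=\sigma .\tag{2}$$

We use the following facts [ST, An]. The flow exists for every $K$ and shrinks it to the origin at a finite *extinction time* $T(K)$. If $K$ is smooth and positively curved, the solution is smooth and positively curved on $[0,T(K))$. By comparison and scaling, $T(K)$ and $K_t$ are continuous in $(K,t)$. A disc of radius $r$ has radius $(r^{4/3}-\frac43t)^{3/4}$ at time $t$.

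Let $(g_x)_{x\in\mathbb Z^2}$ be independent standard Gaussians. We identify a site $x$ with the cell $x+[0,1)^2$, so that $g$ is a function on $\mathbb R^2$. Write $g(E)=\int_Eg$, and likewise for other fields. Put $\Omega=(0,1)^2$ and
$$t_h(\ell)=\alpha h^{4/3}\log\ell .$$
A Γ-convergence or compactness statement holds *in probability* if every sequence of parameters has a subsequence along which it holds almost surely. The topology is that of $L^1(\Omega)$.

**Theorem 1 (renormalized Wulff shape).** Let $h,\delta\to0$ with $t_h(1/\delta)\to t<T(K)$. Then
$$\mathcal P_\delta(E)=\mathrm{Per}_K(E)-\frac h\delta\int_Eg(x/\delta)\,dx,\qquad E\subset\Omega,$$
Γ-converges in probability to $\mathrm{Per}_{K_t}$. Moreover, for some $c>0$, we have $\mathcal P_\delta\ge c\,\mathrm{Per}$ with probability tending to one.

Next let $W(u)=(1-u^2)^2/4$, $c_0=2\sqrt2/3$, and
$$\mathcal F(u)=\int_\Omega\frac\varepsilon2|\nabla u|^2+\frac{W(u)-g(x/\delta)u}{\varepsilon}\,dx .$$
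Let $\mathcal F^\pm$ equal $\mathcal F$ on $\pm1+H^1_0(\Omega)$ and $+\infty$ elsewhere.

**Theorem 2 (Cahn–Hilliard with random wells).** Let $\varepsilon\to0$ and $\frac\delta\varepsilon|\log\varepsilon|^{3/4}\to\theta\in[0,\infty)$. Put $\theta_c=\frac{c_0}2\big(\frac3{4\alpha}\big)^{3/4}$.

(a) If $\theta<\theta_c$, then in probability $\mathcal F^--\min\mathcal F^-$ Γ-converges to
$$c_0\big(1-(\theta/\theta_c)^{4/3}\big)^{3/4}\,\mathrm{Per}(\{u=1\}),\qquad u\in BV(\Omega;\{\pm1\}),$$
and sequences on which it is bounded are precompact.

(b) If $\theta\ge\theta_c$, the surface tension vanishes in the following sense. For each $\eta>0$, with probability tending to one, every $u\in1+H_0^1$ admits $\tilde u\in-1+H_0^1$ with
$$\|\tilde u-\min(u,1)\|_{L^1}\le\eta,\qquad\mathcal F(\tilde u)\le\mathcal F(u)+\eta .$$
In particular, $\mathcal F^--\min\mathcal F^-$ does not Γ-converge to a positive multiple of the perimeter.

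Thus the threshold for homogenization to the averaged potential is $\delta\ll\varepsilon|\log\varepsilon|^{-3/4}$.

For the RFIM on a finite set $A\subset\mathbb Z^2$ with boundary condition $\omega$, let $Z_A^\omega$ and $\langle\cdot\rangle_A^\omega$ be the partition function and expectation for the weight
$$\exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap A\ne\emptyset}s_xs_y+\beta h\sum_{x\in A}g_xs_x\Big).$$
Fix $\beta\in(\beta_c,\infty]$, where $\beta=\infty$ refers to ground states. Let $m_\beta$ be the spontaneous magnetization of the pure model. Let $\tau_\beta$ be its surface tension, that is, the norm for which the two-point function at the dual temperature satisfies
$$\langle s_0s_x\rangle_{\beta^*}=e^{-\tau_\beta(x)+o(|x|)}.\tag{3}$$
Both are known explicitly. Let $K^\beta$ have support function $\tau_\beta/(2\beta m_\beta)$. At zero temperature put $m_\infty=1$ and $K^\infty=[-1,1]^2$. Write $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$.

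**Theorem 3 (sharp correlation length).** Let $h\to0$ and $L\to\infty$ with $t_h(L)\to t\in[0,\infty]$. Then
$$\mathbb E\langle s_0\rangle^+_{\Lambda_L}\to\begin{cases}m_\beta&\text{if }t<T(K^\beta),\\0&\text{if }t>T(K^\beta).\end{cases}$$
Hence, for every $m\in(0,m_\beta)$, the correlation length $\psi=\min\{L:\mathbb E\langle s_0\rangle^+_{\Lambda_L}\le m\}$ satisfies
$$\lim_{h\to0}h^{4/3}\log\psi=\frac{T(K^\beta)}{\alpha}.$$

We treat only Gaussian disorder. We do not evaluate $\alpha$, and we do not describe the RFIM at $t=T(K^\beta)$.

### Inputs and credit

Besides (1), the facts about (2), and standard tools, we use two known estimates. Let $\partial A$ denote the edge boundary, and for a field $\varphi$ supported in a lattice square put
$$\|\varphi\|_*=\max_{A\neq\emptyset}\frac{|\varphi(A)|}{|\partial A|}.$$
The first estimate is the lattice animal bound [DW], which goes back to [LS] and [Ta, §4.7]:
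$$\mathbb E\|g1_{\Lambda_n}\|_*\le C(\log n)^{3/4},\qquad n\ge2.\tag{4}$$
By the isoperimetric inequality, $\|g1_{\Lambda_n}\|_*$ is a $1$-Lipschitz function of $g$, so it has Gaussian concentration. The second estimate is the skeleton bound (18) for the pure Ising model.

The strategy of coarse-graining a curve and linearizing its length is that of [COP]. We replace their regularity theory for minimizers by a truncation that applies to every curve. Lemma 11 adapts the polygon growth of [DW], and the substitution in Lemma 8 is in the spirit of [LM]. The flow (2) is natural because white noise is invariant under area-preserving linear maps; the same symmetry produces it in [AGLM, CS].

## 2. Gaussian estimates

Let $\xi$ be white noise and let $\xi_r$ be its average over the squares of the grid $r\mathbb Z^2$. We take $g=\xi_1$.

A *path* $P=(x_0,\dots,x_n)$ is polygonal, with length $|P|$ and $\#P=n$ edges. Let $w_P$ be the winding number of $P$ closed by its chord. Since $w_P$ is integer-valued, the Sobolev inequality gives
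$$\|w_P\|_{L^1}\le\|w_P\|_{L^2}^2\le C|P|^2.\tag{5}$$

The noise of the signed triangle $(0,x,y)$ has a version $I(x,y)$ continuous in $(x,y)$. Thus
$$\xi(P)=\sum_i I(x_{i-1},x_i)-I(x_0,x_n)$$
is a version of $\int w_P\,\xi$ defined for all paths at once. It is unchanged by subdividing edges, and it is the sum of the noises of at most $\#P$ triangles with vertices on $P$. If $Q$ is obtained by replacing subpaths $P_j$ of $P$ by their chords, then
$$w_P=w_Q+\sum w_{P_j},\qquad\xi(P)=\xi(Q)+\sum\xi(P_j).\tag{6}$$
The law of this process is invariant under rigid motions and under the rescaling $\xi(rP)/r$. We identify functions with their graphs; the sign convention does not affect (1).

Put $\mu=h^{1/5}$ and $\mathbb L=\exp(C_0h^{-4/3})$, where $C_0$ is fixed and as large as needed. All sets and paths lie in $[-\mathbb L,\mathbb L]^2$, and all scales $r,R,\ell$ lie in $[1/\mathbb L,\mathbb L]$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-ch^{-8/5})$ for small $h$. Since $8/5>4/3$, we may intersect $\mathbb L^{O(1)}$ such events when the bound is uniform.

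**Lemma 4.** Fix scales $1$ and $\ell=\ell(h)$. The following hold w.o.p.

(a) For all $r$, every triangle $\Delta$ of diameter at most $r$ satisfies $h|\xi(\Delta)|\le\mu r$.

(b) For $r\in\{1,\ell\}$ we have $h|\xi_r|\le C\mu/r$, and every closed path satisfies
$$h\Big|\xi(P)-\int\xi_rw_P\Big|\le C\mu\,(|P|+r\,\#P).$$

*Proof.* By the Dudley and Borell inequalities, the supremum of $|\xi(\Delta)|$ over triangles in a unit square has a Gaussian tail. Rescale, and take a union bound over dyadic $r$ and covering squares. Since $(\mu/h)^2=h^{-8/5}$, this proves (a). The bound on $\xi_r$ follows.

For the last estimate, subdivide $P$ into $O(|P|/r+\#P)$ edges of length at most $r$. Move the vertices to $r\mathbb Z^2$ and replace each edge by two axis-parallel ones. This changes $w_P$ by $O(1)$ triangles of diameter $O(r)$ per edge. For the resulting grid path the two quantities agree. ∎

**Lemma 5.** Fix $\kappa>0$ and let $N$ be a power of two with $t_h(N)\to\kappa^4$. Put $c_1=2(2/3)^{3/4}$. The following hold w.o.p., with $C$ universal.

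(a) Every path in $[-2,2]^2$ satisfies $h|\xi(P)|\le C\kappa^3|P|+\#P/N^2$.

(b) The maximum $S(D)=\max\{\xi(f):f\in\mathcal H_N,\ \int f'^2\le D\}$ satisfies
$$hS(D)=c_1\kappa^3D^{1/4}+o(1)\quad\text{uniformly for }D\in[0,1].$$

*Proof.* (a) Let $r=N^{-6}$. Averaging over grid squares does not increase the $\ell^1$ total variation. Hence the coarea formula, (4) and concentration give $h|\int\xi_rw_P|\le C\kappa^3|P|$ for all $P$.

For triangles, the process $\xi(\Delta)-\int\xi_rw_\Delta$ has variance $O(r)$, and its canonical metric is dominated by that of $\xi(\Delta)$. By the Dudley and Borell inequalities, its supremum is at most $N^{-2}$ w.o.p. Now sum over triangles.

(b) Vertical scaling shows that $S(D)$ has the law of $D^{1/4}S(1)$. Also $\operatorname{Var}\xi(f)=\|f\|_{L^1}\le\sqrt D$. Thus
$$S(D)=D^{1/4}(\bar S+Z_D),\qquad \bar S=\mathbb ES(1),$$
where the $Z_D$ have uniform Gaussian tails.

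Use monotonicity in $D$ and a union bound over $D=(1+\eta)^j$, $j\ge0$, with $\eta$ small. Together with (1), this shows first that $\bar S\to\infty$, and then that in probability
$$\alpha\log N\sim\max_D\big(S(D)-D/2\big)\sim\max_D\big(\bar SD^{1/4}-D/2\big)=\tfrac32(\bar S/2)^{4/3}.$$
Therefore $h\bar S\to c_1\kappa^3$. Finally, w.o.p. $h|Z_D|\le\mu$ for all $D\in h\mathbb N\cap(0,2]$, and monotonicity gives the claim. ∎

## 3. Renormalization of the surface tension

For paths we evaluate $\sigma_s$ on tangents instead of normals, and write $\sigma_s(P)=\sum\sigma_s(x_i-x_{i-1})$. This amounts to rotating $K$ by $\pi/2$, which commutes with the flow.

**Lemma 6 (one time step).** Let $K$ be smooth and positively curved, and let $t<T(K)$. There is $C=C(K,t)$ with the following property. Fix a small $\kappa>0$ and $s\in[0,t-\kappa^4]$, and take $N$ as in Lemma 5. Then w.o.p., for all $x,y,R$:

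(a) Every path from $x$ to $y$ with $\#P\le N$ and $|P|\le R$ satisfies
$$\sigma_s(P)-h\xi(P)\ge\sigma_{s+\kappa^4}(y-x)-C\kappa^5R.$$

(b) If $R=|y-x|$, there is a path from $x$ to $y$ with $N$ edges, each of length at least $R/(2N)$, such that $|P|\le(1+C\kappa^4)R$ and
$$\sigma_s(P)-h\xi(P)\le\sigma_{s+\kappa^4}(y-x)+C\kappa^5R.$$

*Proof.* Move the endpoints to a dyadic grid of mesh comparable to $hR/N$. This changes $w_P$ by at most four triangles of diameter $O(R)$, so by Lemma 4(a) all terms change by $o(R)$. In (a) we may also round $R$ up to a power of two. By a union bound it suffices to treat fixed $x,y,R$. By invariance, take $x=0$, $y=ae_1$ and $R=1$.

Write $\sigma=\sigma_s$ and $\rho=(\sigma+\sigma'')(e_1)$. By (2) and a direct calculation,
$$\sigma(e_1)-\sigma_{s+\kappa^4}(e_1)+O(\kappa^8)=\kappa^4\rho^{-1/3}=\max_{D\ge0}\Big(c_1\kappa^3D^{1/4}-\frac\rho2D\Big).\tag{7}$$
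The maximum is attained at $D_*=\frac23\kappa^4\rho^{-4/3}$.

*Flattening.* Let $P$ go from $0$ to $ae_1$ with $\#P\le N$ and $|P|\le2$, and put $X=|P|-a$. We claim that successive replacements of subpaths by chords turn $P$ into the graph of a function $f$, affine on each $[ia/N,(i+1)a/N]$, with
$$|f'|\le2\kappa,\qquad h|\xi(P)-\xi(f)|\le C\kappa X+o(1).\tag{8}$$

Let $\gamma$ be the arclength parametrization and $q=|\gamma'-e_1|^2$, so that $\int q=2X$. If $2X>\kappa^2|P|$, call the whole parameter interval bad. Otherwise use the rising sun construction
$$\Phi(u)=\int_0^u(q-\kappa^2),\qquad\Psi(u)=\max\Big(\min_{[0,u]}\Phi,\ \Phi(|P|)\Big),$$
and call the components of $\{\Phi\ne\Psi\}$ bad. The function $\Psi$ is nonincreasing, agrees with $\Phi$ at both endpoints, and is constant on each bad interval. So $q$ has mean $\kappa^2$ on each bad interval, and $q\le\kappa^2$ almost everywhere else. Each bad interval contains a vertex.

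In both cases there are at most $N$ bad intervals, of total length at most $2X/\kappa^2$. Replace the corresponding subpaths by chords. By Jensen's inequality, the result is a graph with slopes at most $2\kappa$ and $O(N)$ edges. By (6) and Lemma 5(a), $h\xi$ changes by at most $C\kappa^3X/\kappa^2+o(1)$.

Now interpolate this graph at the points $ia/N$. This removes $O(N)$ triangles of diameter $O(1/N)$, which changes $h\xi$ by $O(\mu)$. This proves (8). Taylor expansion also gives
$$\sigma(f)-a\sigma(e_1)=(1+O(\kappa))\frac\rho2\int_0^af'^2.\tag{9}$$

*Proof of (a).* Put $Y=\sigma(P)-a\sigma(e_1)$. Since $\sigma-c|\cdot|$ is convex for some $c>0$, we have $Y\ge cX$. Also $\sigma(P)\ge\sigma(f)$. Put $D=a^{-1}\int f'^2\le4\kappa^2$, with $D=0$ if $a=0$. By (8), (9) and Lemma 5(b) rescaled to $[0,a]$,
$$Y-h\xi(P)\ge(1-C\kappa)Y-h\xi(f)-o(1)\ge a\Big((1-C\kappa)\frac\rho2D-c_1\kappa^3D^{1/4}\Big)-o(1).$$
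The right side is at least $-a\kappa^4\rho^{-1/3}-C\kappa^5$. Now use (7).

*Proof of (b).* Here $a=1$. Flatten the graph that attains $S(D_*)$. It has $X\le D_*/2$, and taking chords does not increase the Dirichlet energy. Hence $\int f'^2\le D_*$ and $h\xi(f)\ge c_1\kappa^3D_*^{1/4}-C\kappa^5$. Conclude by (7) and (9). ∎

**Proposition 7.** Let $K$ be any origin-symmetric convex body, and let $\ell\ge1$ with $t_h(\ell)\to t<T(K)$. Put
$$\zeta=\xi_1-\xi_\ell,\qquad J(E)=\mathrm{Per}_K(E)-h\zeta(E).$$
There are $c,C>0$ such that, for each $\eta\in(0,1)$, the following hold w.o.p.

(i) Every set $E$ of finite perimeter satisfies $h|\zeta(E)|\le\mathrm{Per}_K(E)-c\,\mathrm{Per}(E)$.

(ii) For every such $E$ there is $v\in BV(\mathbb R^2)$ with $\|v-1_E\|_{L^1}\le C\ell\,\mathrm{Per}(E)$ and
$$J(E)\ge\int\sigma_t(Dv)-\eta\,\mathrm{Per}(E).$$

(iii) Let $\Pi$ be a simple polygon with sides at least $\ell$. Then $h|\zeta(\Pi)|\le C\mu\,\mathrm{Per}(\Pi)$. Moreover, let $x_0\in\Pi$ have distance more than $h\ell$ from $\partial\Pi$. Then there is a simple polygon $B\ni x_0$, with $\partial B$ in the $h\ell$-neighbourhood of $\partial\Pi$, such that
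$$J(B)\le\mathrm{Per}_{K_t}(\Pi)+\eta\,\mathrm{Per}(\Pi),\qquad\mathrm{Per}(B)\le C\,\mathrm{Per}(\Pi).$$

*Proof.* (ii) By continuity of the flow, we may replace $K$ by a slightly smaller smooth, positively curved body, and prove the bound with $\sigma_{t'}$ for some $t'>t$ close to $t$. Choose $n$ large and $\kappa^4=t'/n$. Then $N^n\ge2\ell$ for small $h$.

Suppose a path from $x$ to $y$ has $N^n$ edges, each of length at most $R/N^n$. Replace blocks of $N$ edges by chords, $n$ times. By (6) and Lemma 6(a),
$$\sigma(P)-h\xi(P)\ge\sigma_{t'}(y-x)-Cn\kappa^5R\ge\sigma_{t'}(y-x)-C\kappa R.\tag{10}$$

By approximation and lower semicontinuity, we may assume that $E$ is polygonal. Then $1_E=\sum w_\gamma$, summed over the oriented boundary loops. Loops with $|\gamma|\le1$ satisfy $h|\int\zeta w_\gamma|\le C\mu|\gamma|$ and may be discarded.

Cut any other loop into $\lceil|\gamma|/\ell\rceil$ arcs of equal length $R\in[\frac12,\ell]$. Cut each of these into $2^j\in[R,2R]$ equal arcs. Let $Q_\gamma$ and $P_\gamma$ be the corresponding coarse and fine inscribed closed paths. Then $\#P_\gamma\le2|\gamma|$, and either $Q_\gamma$ is a point or $\ell\,\#Q_\gamma\le2|\gamma|$. By (5),
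$$\|w_\gamma-w_{P_\gamma}\|_{L^1}\le C|\gamma|,\qquad\|w_\gamma-w_{Q_\gamma}\|_{L^1}\le C\ell|\gamma|.$$
Lemma 4(b) therefore gives
$$h\int\zeta w_\gamma=h\xi(P_\gamma)-h\xi(Q_\gamma)+O(\mu|\gamma|).$$
Subdivide the edges of $P_\gamma$ evenly and apply (10) to the part over each edge of $Q_\gamma$. This yields
$$\sigma(\gamma)-h\int\zeta w_\gamma\ge\sigma_{t'}(Q_\gamma)-C(\kappa+\mu)|\gamma|.$$
Sum over the loops and take $v=\sum w_{Q_\gamma}$.

(i) Apply (ii) to $\pm\xi$ and to a body $(1-c')K$ whose extinction time still exceeds $t$, with $\eta$ small.

(iii) The first bound follows from Lemma 4(b). If $t=0$, take $B=\Pi$. Otherwise use a slightly larger smooth, positively curved body and a time $t'<t$ close to $t$. Again put $\kappa^4=t'/n$ with $n$ large.

Divide the sides of $\Pi$ into segments with lengths in $[h^2\ell,2h^2\ell]$. Refine every edge $n$ times by Lemma 6(b), using $s=(n-1)\kappa^4,\dots,0$ in turn. Lengths grow by a factor at most $(1+C\kappa^4)^n\le C$, and the final edges have length at least $h^2\ell/(2N)^n\ge1$.

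We obtain a closed path $P$ in the $h\ell$-neighbourhood of $\partial\Pi$, with $\#P\le|P|\le C\,\mathrm{Per}(\Pi)$ and
$$\sigma(P)-h\xi(P)+h\xi(\partial\Pi)\le\mathrm{Per}_{K_t}(\Pi)+\tfrac\eta2\mathrm{Per}(\Pi).$$
By (5) and (6), $w_P(x_0)=1$ and $\|w_P-1_\Pi\|_{L^1}\le\ell\,\mathrm{Per}(\Pi)$. So by Lemma 4(b), the left side equals $\sigma(P)-h\int\zeta w_P+O(\mu\,\mathrm{Per}(\Pi))$.

Decompose $P$ into simple loops and backtracks. Then $w_P=\sum\pm1_{B_i}$ with $\sum\mathrm{Per}_K(B_i)\le\sigma(P)$. By (i), each term $\mathrm{Per}_K(B_i)\mp h\zeta(B_i)$ is nonnegative. Some positively oriented loop surrounds $x_0$; let $B$ be its interior and discard the other loops. The bound on $\mathrm{Per}(B)$ follows from (i). ∎

**Proof of Theorem 1.** Take $\ell=\max(1,h^{1/10}/\delta)$. Then $t_h(\ell)\to t$ and $\ell\delta\to0$. By Lemma 4(b),
$$\mathcal P_\delta(E)=\delta J(E/\delta)+O(h^{1/10}|E|).$$
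Since $|E|\le\mathrm{Per}(E)$ for $E\subset\Omega$, part (i) gives coercivity. By Borel–Cantelli, along a subsequence Proposition 7 almost surely holds eventually for each $\eta$. Part (ii) and lower semicontinuity of $\int\sigma_t(Dv)$ then give the liminf inequality.

For the limsup inequality it suffices, by density, to treat sets $E\Subset\Omega$ bounded by finitely many disjoint simple polygonal curves. Apply (iii) to each curve, with $-\xi$ in place of $\xi$ for the holes. The new curves have the same nesting and bound a recovery sequence. ∎

## 4. Proof of Theorem 2

Put $h=2\delta/\varepsilon$ and let $K$ be the disc of radius $c_0$. Then $h\to0$, $|\log\varepsilon|\le Ch^{-4/3}$, and $t_h(1/\delta)\to\alpha(2\theta)^{4/3}$. This limit is less than $T(K)=\frac34c_0^{4/3}$ exactly when $\theta<\theta_c$. In that case the radius of the evolved disc is the constant in part (a).

Let $\mathcal M(v)=\int_\Omega\frac\varepsilon2|\nabla v|^2+\frac1\varepsilon W(v)$ and $\chi_0(v)=(2+3v-v^3)/4$. Let $\chi$ equal $\chi_0$ on $[-1,1]$, $0$ below $-1$, and $1$ above $1$. Then
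$$|\chi-\chi_0|\le W,\qquad c_0\int|\nabla\chi(v)|\le\mathcal M(v).\tag{11}$$

**Lemma 8 (removing the motion of the wells).** With probability tending to one there are Lipschitz functions $m,a$, with $m=a-1=0$ on $\partial\Omega$ and $\|m\|_\infty+\|a-1\|_\infty=o(1)$, that have the following properties. The functions $u^\pm=m\pm a$ satisfy $\mathcal F(u^+)-\mathcal F(u^-)=o(1)$. Uniformly in $v\in\pm1+H_0^1$,
$$\mathcal F(m+av)-\mathcal F(u^\pm)=(1+o(1))\mathcal M(v)\pm\frac2\varepsilon\int g(x/\delta)\chi(\mp v).\tag{12}$$
Uniformly in $\varphi\in BV$ with compact support in $\Omega$,
$$\frac1\varepsilon\Big|\int g(x/\delta)\varphi\Big|\le o(1)\Big(\frac1\varepsilon\|\varphi\|_{L^1}+\int|D\varphi|\Big).\tag{13}$$

*Proof.* Rescale to $U=\Omega/\varepsilon$. Then $\mathcal F=\varepsilon F$, where $F(u)=\int_U\frac12|\nabla u|^2+W(u)-g_*u$ and $g_*$ has cells of side $h/2$.

*Pure phases.* Let $G=(2-\Delta)^{-1}$ on $U$ with Dirichlet conditions. By odd reflection, its kernel and the gradient of its kernel are bounded by $Ce^{-|x-y|}/|x-y|$. So $Gg_*(x)$ and $\nabla Gg_*(x)$ are Gaussian with variance $O(h^2\log(1/h))$. When $\|g_*\|_\infty\le1/h$, the $C^{1,1/2}$ norm of $Gg_*$ is $O(1/h)$. A union bound on a grid of mesh $h^4$, using $3/2>4/3$, shows that the symmetric event
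$$\mathcal G=\{\|Gg_*\|_{W^{1,\infty}}\le h^{1/4}\}$$
has probability tending to one.

On $\mathcal G$, the contraction principle in $L^\infty$ solves
$$y^\pm=G\big(g_*\mp3(y^\pm)^2-(y^\pm)^3\big)$$
with $\|y^\pm\|_{W^{1,\infty}}\le Ch^{1/4}$. Since $G$ is bounded on $L^2$, the map $(g_x)\mapsto y^\pm$ is $Ch$-Lipschitz from $\mathcal G$, with the Euclidean norm, to $L^2(U)$.

The functions $u^\pm=\pm1+y^\pm$ are critical points of $F$. Write $u^\pm=m\pm a$. Then
$$-\Delta m+(m^2+3a^2-1)m=g_*,\qquad\Delta a=(a^2+3m^2-1)a.$$
The first equation can be written as
$$4ma^3=2g_*+2\Delta m+\mathcal R,\qquad\mathcal R=2m(a-1)^2(2a+1)-2m^3.$$

*The remainder.* Under $g\mapsto-g$, the function $m$ changes sign and $a$ is unchanged. So $\mathcal R$ is odd in $g$. It satisfies $\|\mathcal R\|_\infty\le Ch^{3/4}$ and is $Ch^{3/2}$-Lipschitz as a map into $L^2(U)$.

Extend $\mathcal R$ by zero and write $\mathcal R=\operatorname{div}(k*\mathcal R)$ with $k(x)=x/(2\pi|x|^2)$. Let $\tilde k(x)=x/(2\pi\max(1,|x|^2))$. Then $(k-\tilde k)*\mathcal R=O(h^{3/4})$. For $x\in\bar U$, the value $\tilde k*\mathcal R(x)$ is an odd function of $g\in\mathcal G$ with Lipschitz constant
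$$Ch^{3/2}|\log\varepsilon|^{1/2}\le Ch^{5/6}.$$
Take a Lipschitz extension to all $g$ and antisymmetrize it. By Gaussian concentration, its modulus exceeds $h^{1/8}$ with probability at most $C\exp(-ch^{-17/12})$. Since $17/12>4/3$ and $|\nabla\tilde k*\mathcal R|\le Ch^{-4/3}$, a union bound on a grid of mesh $h^2$ gives
$$4ma^3=2g_*+\operatorname{div}z,\qquad z=2\nabla m+k*\mathcal R,\qquad\|z\|_{L^\infty(U)}=o(1).\tag{14}$$

*An exact identity.* Let $\varphi=1+v\in H^1_0(U)$, so that $m+av=u^-+a\varphi$. Expand $F$ around the critical point $u^-$. Use $\int|\nabla(a\varphi)|^2=\int a^2|\nabla\varphi|^2-a\Delta a\,\varphi^2$ and the equation for $a$. The terms without derivatives sum to
$$(a^4-3ma^3)\varphi^2+(ma^3-a^4)\varphi^3+\tfrac14a^4\varphi^4=a^4W(v)-4ma^3\chi_0(v).$$
Thus
$$F(m+av)-F(u^-)=\int_U\frac{a^2}2|\nabla v|^2+a^4W(v)-4ma^3\chi_0(v).$$
With (11) and (14), this proves (12) for the lower sign. The upper sign follows by symmetry. Estimate (13) follows from (14) and $m=o(1)$.

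Finally, testing the equation for $m$ with $a-1$ gives $F(u^+)-F(u^-)=-\int_U(2g_*+\mathcal R)$. Here $\varepsilon\int_Ug_*$ has variance $O(h^2)$, and $\varepsilon|\int_U\mathcal R|\le4\|k*\mathcal R\|_{L^\infty(U)}=o(1)$. ∎

**Proof of (a).** For $v\in-1+H_0^1$ put $E_s=\{\chi(v)>s\}$. By the coarea formula,
$$\mathcal M(v)-\frac2\varepsilon\int g(x/\delta)\chi(v)=\Big[\mathcal M(v)-c_0\int|\nabla\chi(v)|\Big]+\int_0^1\mathcal P_\delta(E_s)\,ds.\tag{15}$$
The bracket is nonnegative and $\mathcal P_\delta\ge c\,\mathrm{Per}$, so (15) is at least $c'\mathcal M(v)$. By (12), $u^-$ minimizes $\mathcal F^-$, and a bound on the excess energy gives a bound on $\mathcal M(v)$. Compactness now follows from the Modica–Mortola theorem [Mo].

If $m+av\to2\cdot1_E-1$, then $E_s\to E$ for every $s\in(0,1)$. So (12), (15), Fatou's lemma and Theorem 1 give the liminf inequality.

For the upper bound, let $B\subset\Omega$ lie at distance $\gg\varepsilon$ from $\partial\Omega$. Assume that $\partial B$ consists of boundedly many simple closed curves of bounded total length. Let $q$ be $(1+\eta')\tanh(\cdot/\sqrt2)$ truncated at $\pm1$. Its energy density $\frac12q'^2+W(q)$ is even, compactly supported and nonincreasing on $[0,\infty)$. For small $\eta'$ its integral is at most $c_0+\eta$.

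Put $v_B=q(d_B/\varepsilon)$, where $d_B$ is the signed distance, positive in $B$. The $r$-neighbourhood of a curve $\gamma$ has area at most $2r|\gamma|+\pi r^2$. Hence $\mathcal M(v_B)\le(c_0+\eta)\mathrm{Per}(B)+o(1)$. Applying (13) to $\chi(v_B)-1_B$ gives
$$\mathcal F(m+av_B)-\mathcal F(u^-)\le\mathcal P_\delta(B)+\eta\,\mathrm{Per}(B)+o(1).\tag{16}$$
Apply this to the recovery sets of Theorem 1 and let $\eta\to0$.

**Proof of (b).** Choose $t\in(0,T(K))$ so that $K_t$ has radius at most $\eta$. Take $t_h(\ell)\to t$ and $d=\ell\delta$. Then $\varepsilon\ll d\ll1$. Apply Proposition 7(iii) to the square $(d,1-d)^2/\delta$ and its centre, and rescale the resulting polygon to a set $B\subset\Omega$.

The contribution of $\xi_\ell$ to $\mathcal P_\delta(B)$ is $o(1)$. Indeed, the contribution of the square is Gaussian with variance at most $h^2$, and that of its symmetric difference with $B$ is $O(\mu)$ by Lemma 4(b). So (16), with a sufficiently accurate profile, shows that $w=m+av_B$ satisfies
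$$\mathcal F(w)\le\mathcal F(u^-)+C\eta$$
with $C$ universal.

Given $u\in1+H^1_0$, put $\tilde u=\min(u,w)$ and write $\max(u,w)=m+av$. Since $v\ge v_B$, the function $\chi(-v)$ is supported within distance $2d$ of $\partial\Omega$. Subsets $E$ of this layer satisfy $|E|\le Cd\,\mathrm{Per}(E)$. By Proposition 7(i) and Lemma 4(b), they therefore satisfy
$$\frac2\varepsilon\Big|\int_Eg(x/\delta)\Big|\le(c_0-c/2)\,\mathrm{Per}(E).$$
By (11), (12) and coarea, $\mathcal F(\max(u,w))\ge\mathcal F(u^+)$. Consequently
$$\mathcal F(\tilde u)-\mathcal F(u)=\mathcal F(w)-\mathcal F(\max(u,w))\le C\eta+o(1).$$
Also $\|\tilde u-\min(u,1)\|_{L^1}\le\|w-1\|_{L^1}=o(1)$. This proves the first assertion.

By symmetry, it follows that $\min\mathcal F^+-\min\mathcal F^-\to0$. Suppose the Γ-limit were a positive multiple of the perimeter. By symmetry again, there would be almost minimizers of $\mathcal F^+$ converging to $1$. The first assertion turns them into almost minimizers of $\mathcal F^-$ converging to $1$. This contradicts the liminf inequality, since $\mathrm{Per}(\Omega)>0$. ∎

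## 5. The RFIM before extinction

From now on $K=K^\beta$. Define
$$\Gamma_A=\frac1{2\beta}\log\frac{Z_A^+}{Z_A^-},$$
taking the limit when $\beta=\infty$.

**Proposition 9.** Let $\Lambda$ be a lattice square of side $\ell$, with $t_h(\ell)\to t<T(K)$. Then w.o.p., for all $A\subset\Lambda$ and $x\in A$,
$$|\Gamma_A-m_\beta hg(A)|\le o(1)|\partial A|,\qquad\langle s_x\rangle_A^+\ge m_\beta-o(1).$$

This gives the first case of Theorem 3. The matching upper bound there follows from monotonicity in $L$ and continuity in $h$ at fixed $L$.

*Proof.* Set $g=0$ outside $\Lambda$. Intersecting a set with $\Lambda$ does not increase $\mathrm{Per}_K$, and $|E|\le\ell\,\mathrm{Per}(E)$ for $E\subset\Lambda$. So Proposition 7(i) and Lemma 4(b) give, w.o.p.,
$$h\|g\|_\infty\le C\mu,\qquad h|g(E)|\le(1-c)\mathrm{Per}_K(E)\quad\text{for all bounded }E.\tag{17}$$
If $\beta=\infty$, this says that both ground states in $A$ are constant, and we are done.

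Let $\beta<\infty$. We use Peierls contours with the usual corner-splitting rule. The skeleton bound [Pf, PV] (see also [BIV]) concerns the pure model in a square with plus boundary condition. It states that for every closed path $P$ with vertices in the dual lattice,
$$\sum_\gamma\mathrm{Prob}(\gamma\text{ is a contour})\le e^{-\tau_\beta(P)},\tag{18}$$
where $\gamma$ ranges over the contours that visit the vertices of $P$ in cyclic order.

*Step 1: a local approximation of the magnetization.* For $\lambda\in[-1,1]$, let $M_A^\lambda(x)$ be $\langle s_x\rangle^+_A$ with field $\lambda hg$. Put $M_d^\lambda(x)=M^\lambda_{x+\Lambda_d}(x)$. By FKG, $M_A^\lambda(x)$ decreases as $A$ grows.

Let $r=\lceil h^{-1/100}\rceil$ and $R=\lceil h^{-4}\rceil$. Let $[\,\cdot\,]_b$ denote truncation to $[-b,b]$. Define
$$\hat M^\lambda=m_\beta+[M_r^\lambda-m_\beta]_{r^{-4}}+[M_R^\lambda-M_r^\lambda]_{R^{-4}},$$
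$$\rho_x^\lambda=hg_x\big(\hat M^\lambda(x)+\hat M^{-\lambda}(x)-2m_\beta\big).$$
We claim that w.o.p.
$$\int_0^1\|\rho^\lambda\|_*\,d\lambda\le Cr^{-2}.\tag{19}$$

The field $\rho^\lambda$ is a sum of two fields $hg_x\varphi_x$, one for each $d\in\{r,R\}$. Here $\varphi_x$ is an even function of $g|_{x+\Lambda_d}$, and $|\varphi_x|\le2d^{-4}$. Split the sites into $(2d+1)^2$ classes such that, within each class, the boxes $x+\Lambda_d$ are disjoint.

Flipping the sign of $g$ independently on these boxes preserves its law and every $\varphi_x$ in the class. So Kahane's contraction principle applies to each class. With (4) and concentration, it gives
$$\big\|\,\|\rho^\lambda\|_*\big\|_{L^p(\mathbb P)}\le Cr^{-2}h\,\big\|\,\|g\|_*\big\|_{L^p(\mathbb P)}\le Cr^{-2}(1+h\sqrt p).$$
Markov's inequality with $p=h^{-2}$ proves (19). The rest of the proof is deterministic, given (17) and (19).

*Step 2: a bootstrap hypothesis.* Fix a square $\Lambda'\supset\Lambda+\Lambda_R$ so large that $M^0_{\Lambda'}\le m_\beta+e^{-\sqrt r}$ on $\Lambda$. Consider the condition
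$$M_d^\lambda(x)-M_{\Lambda'}^\lambda(x)\le e^{-\sqrt d}\qquad\text{for all }x\in\Lambda,\ r\le d\le R.\tag{20}$$

Suppose (20) holds at $0$ and at $\lambda$. Then
$$|M_r^\lambda-m_\beta|\le C\mu r^2+2e^{-\sqrt r},\qquad |M_R^\lambda-M_r^\lambda|\le e^{-\sqrt r}.$$
Both truncations are inactive, so $\hat M^\lambda=M_R^\lambda$ on $\Lambda$. If $x\in\Lambda$ and $x+\Lambda_d\subset A\subset\Lambda'$ with $r\le d\le R$, monotonicity gives $|M_A^\lambda(x)-\hat M^\lambda(x)|\le e^{-\sqrt d}$.

Since $|\Lambda|e^{-\sqrt R}\le1$, summing over $x$ yields
$$\sum_{x\in A}h|g_x|\,|M_A^\lambda(x)-\hat M^\lambda(x)|\le C\mu r^2n\tag{21}$$
whenever the sites of $\Lambda'\setminus A$ adjacent to $A$ can be covered by $n\ge1$ balls of radius $r$.

*Step 3: closing the bootstrap.* Let $\lambda_0\in[0,1]$ and assume (20) for all $|\lambda|<\lambda_0$. We show that (20) holds strictly at $\pm\lambda_0$. By continuity, it then holds on all of $[-1,1]$.

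Let $\nu^\lambda$ be the plus measure on $\Lambda'$ with field $\lambda hg$. Let $\gamma$ be a contour of diameter at least $r$, with interior $A$. Starting at a vertex of $\gamma$, successively mark the first vertex at distance at least $r/2$ from the previous mark. The marks form a closed path $P$, the skeleton, with $n\ge2$ vertices. Using (5),
$$|P|\ge\frac{nr}4,\qquad\operatorname{diam}\gamma\le Cnr,\qquad|\partial A|\le Cnr^2,\qquad\|1_A-w_P\|_{L^1}\le Cnr^4 .$$

Let $\mathcal C_\gamma$ be the event that $\gamma$ is a contour with minus spins on its inner side. This event prescribes certain spins within distance $1$ of $\gamma$. Given it, the remaining interior spins have minus boundary condition and the remaining exterior spins have plus boundary condition.

Apply (21) to these two regions and to $\Lambda'$, using spin-flip symmetry in the interior. For $|\lambda|<\lambda_0$,
$$\frac d{d\lambda}\log\nu^\lambda(\mathcal C_\gamma)=\beta h\sum_xg_x\big(\nu^\lambda[s_x\mid\mathcal C_\gamma]-\nu^\lambda[s_x]\big)=-2\beta m_\beta hg(A)-\beta\rho^\lambda(A)+O(n).$$
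By (17), coarea and $\mu r^4\le1$,
$$2\beta m_\beta h|g(A)|\le(1-c)\tau_\beta(P)+Cn.$$
Integrating in $\lambda$ and using (19), we get
$$\nu^{\pm\lambda_0}(\mathcal C_\gamma)\le\nu^0(\mathcal C_\gamma)\,e^{(1-c)\tau_\beta(P)+Cn}.$$

By (18), the contours with a given skeleton thus have total probability at most $e^{-c'rn}$. The contours surrounding a given site $x$ have at most $(Cnr)^2(Cr^2)^n$ skeletons with $n$ vertices. So for $d\ge r$, the probability that some $\mathcal C_\gamma$ occurs, with $\gamma$ surrounding $x$ and of diameter at least $d$, is at most $e^{-c''d}$.

This also bounds the probability that a nearest-neighbour path of minus spins joins $x$ to the outside of $x+\Lambda_d$. Explore the minus clusters from that outside. If there is no such path, then either $s_x$ is revealed to be plus, or $x$ lies in a subset of $x+\Lambda_d$ with plus boundary condition. Hence
$$M_d^{\pm\lambda_0}(x)-M_{\Lambda'}^{\pm\lambda_0}(x)\le2e^{-c''d}<e^{-\sqrt d}.$$

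*Step 4: conclusion.* The magnetization bound follows from $M_A^1\ge M_{\Lambda'}^1\ge M_r^1-e^{-\sqrt r}$. By spin-flip symmetry, (21) and (19),
$$\Gamma_A=\frac h2\sum_{x\in A}g_x\int_{-1}^1M_A^\lambda(x)\,d\lambda=m_\beta hg(A)+O\big((r^{-2}+\mu r^2)|\partial A|\big).\qquad∎$$

## 6. The RFIM after extinction

By monotonicity in $L$, we may assume $t_h(L)\to t_1\in(T(K),\infty)$. Fix $t\in(0,T(K))$ and take $t_h(\ell)\to t$.

Call a continuous function $f:[0,L]\to[0,L/2]$ *admissible* if it is piecewise affine on intervals of length at least $2\ell$, with $|f'|\le h^{-3/4}$ and $\int f'^2\le L$. For $j=0,1,2$ put
$$\Pi_j=\{j\ell<x_1<L-j\ell,\ \ f(x_1)+j\ell<x_2<L-j\ell\}.$$
These polygons have perimeter at most $5L$. Let $V_f$ be the set of cells with centres in $\Pi_0$.

We first show that $\Gamma_{V_f}/L$ is small when $t$ is close to $T(K)$. We then show that a surviving magnetization would make it large for some $f$.

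**Lemma 10.** W.o.p., $|\Gamma_{V_f}|\le6L\max_{S^1}\sigma_t$ for all admissible $f$.

*Proof.* By symmetry it suffices to prove the upper bound. Write $V=V_f$ and fix a small $\eta>0$. Apply Proposition 7(iii) to $\Pi_1$, with $x_0\in\Pi_2$. The curve $\partial\Pi_1$ is at distance at least $c\ell h^{3/4}\gg h\ell$ from both $\Pi_2$ and $\partial\Pi_0$. Hence $\Pi_2\subset B\subset\Pi_0$.

Let $k$ be a large constant. Let $\mathcal T$ be the set of cells with centres within distance $k$ of $\partial B$. Let $B^\circ$ be the set of the other cells with centres in $B$, and put $A=V\setminus B^\circ\supset\mathcal T$. Then
$$|\mathcal T|+|\partial A|\le CkL,\qquad|A|\le C\ell L.$$

Write $\mp$ for the boundary condition that is plus on $B^\circ$ and minus elsewhere. The ratio $Z_V^-/Z_V^+$ is the plus expectation of a decreasing function. The ratio $Z_A^\mp/Z_A^-$ is the minus expectation of an increasing function. By FKG,
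$$\frac{Z_V^-}{Z_V^+}\ge\frac{Z_A^\mp}{Z_A^+},\qquad\frac{Z_A^\mp}{Z_A^-}\ge\frac{Z_{\mathcal T}^\mp}{Z_{\mathcal T}^-}.$$
Therefore
$$\Gamma_V\le\Gamma_A+\frac1{2\beta}\log\frac{Z_{\mathcal T}^-}{Z_{\mathcal T}^\mp}.\tag{22}$$

*The first term.* Remove from $A$ the sites on the lines of a grid of spacing $\lceil\ell/h\rceil$. For a suitable shift of the grid, only $O(hL)$ sites are removed. Each removal changes $\Gamma$ by $O(1)$.

The remaining set splits into non-interacting pieces, one in each grid square. By a union bound, Proposition 9 holds simultaneously in all squares of this size. Hence $\Gamma_A=m_\beta hg(A)+o(L)$. By Lemma 4(b) and the first bound in Proposition 7(iii),
$$hg(A)=h\zeta(\Pi_0\setminus B)+o(L)=-h\zeta(B)+o(L).$$

*The second term.* We claim that it is at most $m_\beta\mathrm{Per}_K(B)+\eta L$ when $k$ is large. Switching off the field in $\mathcal T$ changes it by $O(\mu kL)=o(L)$, so we consider the pure model.

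If $\beta=\infty$, put plus spins on the cells with centres in $B+z$, where $z$ is uniform in $[0,1]^2$. The expected number of disagreeing edges is at most $\mathrm{Per}_K(B)$, which proves the claim.

If $\beta<\infty$, then $Z^\mp_{\mathcal T}/Z^-_{\mathcal T}$ is the wired random-cluster probability that no open path joins the plus and minus boundaries (see [Gr] for this representation and its duality). Take points on $\partial B$ at arclength spacing in $[k_0,2k_0]$, and round them to dual sites $x_i$.

Suppose each $x_i$ is joined to $x_{i+1}$ by a dual-open path within the box of side $k\gg k_0$ centred at $x_i$. The resulting closed path has the same winding number as $\partial B$ about every site outside $\mathcal T$. It therefore separates the two boundaries.

By FKG, duality and comparison of boundary conditions, this event has probability at least $\prod_i\langle s_{x_i}s_{x_{i+1}}\rangle_{\beta^*}$, where each factor is taken in its box with free boundary condition. Choose first $k_0$ and then $k$ large. By (3), the product is at least $\exp(-\tau_\beta(\partial B)-\beta\eta L)$, which proves the claim.

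Now (22) gives $\Gamma_V\le m_\beta J(B)+\eta L+o(L)$. Since $J(B)\le5L(\max\sigma_t+\eta)$, the lemma follows for small $\eta$. ∎

**Lemma 11.** If $\mathbb E\langle s_0\rangle^+_{\Lambda_L}\ge m>0$ and $h$ is small, there is a random admissible $f$ with
$$-\mathbb E\Gamma_{V_f}\ge c(m)\,h\,\big(\log(L/\ell)\big)^{3/4}L.$$

*Proof.* The function $\Gamma_V$ is odd in $g$ and depends only on $g|_V$. For $x\in V$,
$$\frac{\partial\Gamma_V}{\partial g_x}=hD_V(x),\qquad D_V(x)=\tfrac12\big(\langle s_x\rangle_V^+-\langle s_x\rangle_V^-\big)\in[0,1].$$
By FKG, $D_V(x)$ decreases as $V$ grows. In particular $\mathbb ED_V(x)\ge m$ for deterministic $V\subset[0,L)^2$.

*One step.* For deterministic $S\subset V\subset[0,L)^2$ put
$$X=\Gamma_V-\Gamma_{V\setminus S},\qquad\bar X=\mathbb E[X\mid g|_S].$$
Then $X$ is nonincreasing in $g|_{V\setminus S}$. The function $\bar X$ is odd and nondecreasing, and $\mathbb E\bar X^2\le h^2|S|$ by the Gaussian Poincaré inequality.

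Let $Z=g(S)/\sqrt{|S|}$. Gaussian integration by parts gives $\mathbb E[\bar XZ]\ge mh\sqrt{|S|}$. By Cauchy–Schwarz,
$$\mathbb E[\bar XZ]^2\le\mathbb E|\bar X|\cdot\mathbb E[|\bar X|Z^2]\le\mathbb E|\bar X|\cdot h\sqrt{3|S|}.$$
Since $\bar X$ is odd, its positive part satisfies
$$\mathbb E\bar X_+\ge\tfrac14m^2h\sqrt{|S|}.\tag{23}$$

*The construction.* Let $b$ be a large even integer depending only on $m$. Let $n$ be the largest integer with $L/b^n\ge4\ell$, and put $p=n^{-1/2}$. Start with $f=0$.

In generation $k=1,\dots,n$, go through the $b^k$ consecutive intervals of length $L/b^k$. On each, propose adding to $f$ the symmetric tent with slopes $\pm p$. Let $V$ be the current domain and $S$ the set of cells that the proposal would remove. Accept the proposal if the function $\bar X$ associated with $(V,S)$ is positive at the actual field $g|_S$.

The derivatives of the tents are orthogonal, so $\int f'^2\le np^2L=L$. Also $|f'|\le\sqrt n\le Ch^{-2/3}$ and $0\le f\le L/2$. Thus $f$ is always admissible. Counting cells column by column shows that in generation $k$
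$$\tfrac12a_k\le|S|\le2a_k,\qquad a_k=\tfrac p4(L/b^k)^2.$$

*The conditioning is favourable.* Fix a history $H$ of earlier decisions; it determines $V$ and $S$. Earlier acceptances depend only on the field outside $V$, and earlier rejections are decreasing events. So, given the field outside $V\setminus S$, both $1_H$ and $X$ are nonincreasing in $g|_{V\setminus S}$. Harris's inequality gives
$$\mathbb E[1_H1_{\{\bar X>0\}}X]\ge\mathbb E[1_H\bar X_+].$$
Sum over all histories and steps, and use $\mathbb E\Gamma_{V_0}=0$. For the final $f$,
$$-\mathbb E\Gamma_{V_f}\ge\sum_{k=1}^n\mathbb E\,\Sigma_k,$$
where $\Sigma_k$ is the sum of $\bar X_+$ over generation $k$.

*Each generation contributes.* Run generation $k$ from any fixed possible starting domain, with the unconditioned field. Its sets $S$ are then deterministic and disjoint. So (23) and the second moment bound hold conditionally on the earlier steps of that generation. Using $e^{-y}\le1-y+y^2/2$ for $y\ge0$, Chernoff's bound gives
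$$\Sigma_k\ge cm^2b^kh\sqrt{a_k}$$
except with probability $\exp(-cm^4b^k)$.

There are at most $4^{b^{k-1}}$ possible starting domains. For $b$ large, the bound therefore holds for all of them at once with probability at least $1/2$. Hence $\mathbb E\Sigma_k\ge cm^2h\sqrt p\,L$ in the actual construction. Summing over $k$ gives $cm^2hn^{3/4}L$. ∎

**End of the proof of Theorem 3.** The averaged magnetization equals $\mathbb ED_{\Lambda_L}(0)\ge0$. Suppose it is at least $m>0$ along a subsequence. We always have $|\Gamma_{V_f}|\le|\partial V_f|\le CL$, so the exceptional event in Lemma 10 contributes $o(L)$ to the expectation. Lemmas 10 and 11 therefore give
$$c(m)\Big(\frac{t_1-t}\alpha\Big)^{3/4}\le6\max_{S^1}\sigma_t .$$
As $t\uparrow T(K)$, the right side tends to zero. The left side stays bounded away from zero, because $t_1>T(K)$ and $c(m)$ does not depend on $t$. This contradiction completes the proof. ∎
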